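\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\G}{{\mathcal G}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Extendable bundles, \'etale groupoids and Brauer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a normal proper complex threefold whose Brauer group is zero and whose cohomological Brauer group is infinite. This gives a negative answer, for separated schemes, to Grothendieck's question on Azumaya algebras. For every finite group $G$ we construct a normal proper Deligne-Mumford stack of dimension three with a single stacky point, whose stabilizer $G$ acts trivially on the fiber of every vector bundle. Hence separated Deligne-Mumford stacks need not be global quotients. Examples of dimension five are given in all characteristics.
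\end{abstract}

\maketitle

\section{Introduction}

A theorem of Pardon \cite{P} says that every compact orbispace carries a vector bundle on whose fibers the isotropy groups act faithfully, so that it is the quotient of a space by a unitary group. For proper cocompact actions of discrete groups this was known from the work of L\"uck and Oliver \cite{LO}. Pardon remarks that, when the orbispace comes from an algebraic stack, it seems difficult to decide whether such bundles can be algebraic or even holomorphic. Whether every separated Deligne-Mumford stack is a global quotient is a problem that goes back to Edidin, Hassett, Kresch and Vistoli \cite{EHKV}. It is Question 2.1 in the recent survey \cite{AHL}. Positive answers for large classes of smooth stacks are given in \cite{EHKV}, \cite{KV} and \cite{T}.

This problem contains an older one. Grothendieck \cite{Gr} embedded the group $\Br(X)$ of Azumaya algebras on a quasi-compact scheme $X$ in the torsion subgroup $\Br'(X)$ of $H^2(X,{\mathbb G}_m)$, and asked whether the two groups agree. A class in $H^2(X,\mu_n)$ maps into $\Br(X)$ exactly when its gerbe is a global quotient (\cite{EHKV}, Theorem 3.6). Gabber proved that $\Br(X)=\Br'(X)$ for separated unions of two affine schemes \cite{Ga} and for schemes with an ample line bundle \cite{dJ}, and Schr\"oer proved it for separated geometrically normal surfaces \cite{S2}. There is a counterexample in \cite{EHKV}, but it is a quadric cone with a doubled vertex, and the proof depends on the failure of separatedness. We know of no separated counterexample to either question in the literature.

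Our result on stacks can be stated using an analogue of a notion of Cantarero \cite{C}. He calls an equivariant bundle for a Lie groupoid extendable if it is a summand of a bundle pulled back from the space of objects, and he tests whether a groupoid has enough bundles by asking which bundles on its cells are extendable. Up to equivalence, a cell is an action of a compact group, so this is a question about representations. His paper closes with an action of a Kac-Moody group for which only the trivial representations of the maximal torus extend. That paper deals with topological bundles, but the test makes sense for the groupoids that present Deligne-Mumford stacks.

\begin{defn}
Let $\G=(\G_0,\G_1)$ be an \'etale groupoid in schemes and $x$ a closed point of $\G_0$. A representation of the isotropy group $\G_x$ is extendable if it is a summand of the fiber at $x$ of an algebraic $\G$-vector bundle on $\G_0$.
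\end{defn}

By Pardon's theorem, the behaviour of the Kac-Moody example cannot occur topologically on a compact orbispace. We show that it does occur algebraically, for every finite group. The next statement is proved as Theorem \ref{Stack} and Corollary \ref{Quotient}.

\begin{thm}
For every finite group $G$ there is a normal proper Deligne-Mumford stack $\X$ of dimension three over $\C$ with a point of stabilizer $G$, such that the complement of this point is a scheme and only the trivial representations of $G$ are extendable. If $G\neq1$, then $\X$ is not a global quotient. Over any algebraically closed field there are such stacks of dimension five.
\end{thm}

The coarse spaces of these stacks are schemes, and they answer Grothendieck's question. This is Theorem \ref{Brauer}.

\begin{thm}
There is a normal proper integral scheme $X$ of dimension three over $\C$, smooth outside three points, such that
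\[ \Br(X)=0 \qquad\text{and}\qquad (\Q/\Z)^2\subseteq\Br'(X). \]
Over any algebraically closed field there is a normal proper integral scheme of dimension five, smooth outside three points, with $\Br(X)\neq\Br'(X)$.
\end{thm}

Three is the least possible dimension of a normal separated complex example, by \cite{S2} for the second theorem and by the work of Mathur \cite{M} for the first. Our examples are singular, and we make no claim about regular schemes or smooth stacks.

The threefold $X$ is obtained by contracting three disjoint surfaces in a smooth simply connected projective threefold $Y$, which is built in Section 3. One of the surfaces can be given the fundamental group of any smooth projective surface. A representation of $G$ then defines a flat bundle on it, and extendability becomes a question about bundles on $Y$. Call a vector bundle isotrivial if some finite \'etale cover trivializes it. The main step is the following case of Theorem \ref{Rigidity}.

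\begin{thm}
A vector bundle on $Y$ whose restrictions to the three surfaces are isotrivial is trivial.
\end{thm}

The proof has two parts. In Section 4 we use the connectivity theorem of Nori \cite{N} to extend the second Chern character of such a bundle to a fivefold containing $Y$, where it is forced to vanish. In Section 5 we prove that the bundle is semistable, and therefore flat. Section 6 contains the applications to stacks and Brauer groups.

Several ingredients have earlier models. Contracting two negative sections of a ruled variety is a standard source of non-projective normal surfaces \cite{S1}. Bloch observed that transcendental parameters can prevent a Hodge class on a singular variety from being a Chern class (\cite{J}, Appendix A). Voisin \cite{V1} used the vanishing of Chern classes, together with flatness, to show that certain complex tori have few vector bundles. Our use of Bogomolov's inequality together with the Hodge index theorem is modelled on the proofs of restriction theorems (\cite{HL}, Section 7.3).

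\section{Background on groupoids and vector bundles}

This section fixes the terminology and states the results that we take from the literature. Schemes are of finite type over an algebraically closed field $k$, and vector bundles are algebraic and of finite rank.

\begin{defn}
An \'etale groupoid $\G=(\G_0,\G_1)$ is a groupoid in schemes whose source and target maps $s,t:\G_1\to\G_0$ are \'etale. A $\G$-vector bundle is a vector bundle $E$ on $\G_0$ with an isomorphism $s^*E\cong t^*E$ compatible with composition.
\end{defn}

Such a groupoid presents a Deligne-Mumford stack $\X$, which is separated when $(s,t):\G_1\to\G_0\times\G_0$ is finite. The $\G$-vector bundles are the vector bundles on $\X$. We say that $\X$ is a global quotient if $\X\cong[P/GL_n]$ for an algebraic space $P$.

\begin{lemma}\label{Faithful}
If $\X$ is a global quotient, or if it admits a finite flat surjection from an algebraic space, then it has a vector bundle on whose fibers all stabilizers act faithfully.
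\end{lemma}

\begin{proof}
In the first case, use the standard representation of $GL_n$. In the second, push forward the structure sheaf. Its fiber at a point is the coordinate ring of a nonempty finite scheme on which the stabilizer acts freely.
\end{proof}

\begin{example}\label{Flat}
Let $D$ be a smooth connected projective variety and $\tilde D\to D$ a connected \'etale Galois cover with group $G$. A representation $\rho$ of $G$ defines an isotrivial bundle $(\tilde D\times\rho)/G$ on $D$. Its space of sections is $\rho^G$, so the bundle is trivial only if $\rho$ is trivial.
\end{example}

From now until Section 6, the field $k$ is $\C$ or $\Fp$. Accordingly, $H^j(-)$ denotes rational singular cohomology or $l$-adic cohomology, and $\pi_1$ denotes the topological or the \'etale fundamental group. An isotrivial bundle has $\ch_j=0$ in $H^{2j}$ for $j>0$, because pullback to a finite \'etale cover is injective. We write $\Phi$ for the absolute Frobenius if $k=\Fp$. If $k=\C$, we let $\Phi$ be the identity and put $p=1$.

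We will use the Lefschetz theorems in the following form. If $S'$ is a smooth very ample divisor in a smooth connected projective variety $S$, then $H^j(S)\to H^j(S')$ is bijective for $j<\dim S'$ and injective for $j=\dim S'$, and $\pi_1(S')\cong\pi_1(S)$ if $\dim S'\geq2$. In families the cohomological range doubles.

\begin{thm}[Nori]\label{Nori}
Let $S$ be a smooth projective complex variety of dimension $n+h$ with an ample line bundle $L$. For all sufficiently large $m$ the following holds. Let $T\to|mL|^h$ be a smooth morphism from a quasi-projective variety, and let $\mathcal S_T\subset S\times T$ be the corresponding family of complete intersections, which we assume to be smooth of dimension $n$. Then
\[ H^j(S\times T)\longrightarrow H^j(\mathcal S_T) \]
is bijective for $j<2n$ and injective for $j=2n$.
\end{thm}

\begin{proof}
This is Theorem 4 of \cite{N}. See also Theorem 8.1 of \cite{V2}.
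\end{proof}

Let $Y$ be a smooth projective threefold with an ample class $H$. Semistability always refers to the slope $c_1\cdot H^2/\text{rank}$. A torsion-free sheaf is strongly semistable if its pullbacks by all powers of $\Phi$ are semistable.

\begin{prop}\label{Known}
Let $E$ be a vector bundle on $Y$.
\begin{enumerate}
\item For some $e\geq0$, the Harder-Narasimhan factors of $\Phi^{e*}E$ are strongly semistable.
\item A strongly semistable torsion-free sheaf $F$ of rank $r$ satisfies
\[ 2r\ch_2(F)\cdot H\leq c_1(F)^2\cdot H. \]
\item Suppose that $\pi_1(Y)=1$, that $E$ is strongly semistable, that $c_1(E)$ is numerically trivial and that $\ch_2(E)\cdot H=0$. Then $\Phi^{e*}E$ is trivial for some $e\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Over $\C$, (1) is vacuous and (2) is Bogomolov's inequality (\cite{HL}, Theorem 7.3.1). Over $\Fp$ they are Theorems 2.7 and 3.2 of \cite{La}.

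For (3) over $\C$, Theorem 2 of \cite{Si} says that $E$ is an iterated extension of stable bundles with vanishing Chern classes. These come from unitary representations of $\pi_1(Y)$ by \cite{UY}, so they are trivial. The extensions split because $H^1(Y,\OO_Y)=0$.

Over $\Fp$, the bundles $\Phi^{a*}E$ are semistable of fixed rank, with numerically trivial $c_1$ and with $\ch_2\cdot H=0$. Such bundles form a bounded family (\cite{La}, Section 4). Ours are all defined over one finite field, so $\Phi^{a*}E\cong\Phi^{b*}E$ for some $a<b$. A bundle isomorphic to one of its own Frobenius pullbacks is isotrivial (\cite{LS}, Satz 1.4). As $\pi_1(Y)=1$, the bundle $\Phi^{a*}E$ is trivial.
\end{proof}

\section{Three contractible divisors}

Fix a smooth connected projective surface $Z$. We use the same letter for a line bundle, its class and their pullbacks, and we write $N^1$ for the real vector space of numerical divisor classes.

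Let $B=\PP^5\times\PP^5$, with hyperplane classes $e_1$ and $e_2$. Every smooth projective surface embeds in $\PP^5$, so we can place $Z$ in a fiber $\{b\}\times\PP^5$ of the first projection. Choose $N\geq4$ such that the twisted ideal sheaf $I_Z(N,N)$ is globally generated, and put
\[ \alpha=Ne_1+e_2,\qquad \beta=e_1+Ne_2. \]
Let $f$ be a general section of $I_Z\otimes\alpha\otimes\beta=I_Z(N+1,N+1)$. Its zero scheme $\Delta$ is smooth. Away from $Z$ this follows from Bertini's theorem, since the linear system embeds $B-Z$. Along $Z$, the differential of $f$ is a general section of a globally generated bundle of rank $8$ on a surface, so it has no zeros.

In the bundle of lines in $\alpha\oplus\beta\oplus\OO_B$, with homogeneous coordinates $[x:y:z]$, consider the conic bundle
\[ W_0=\{xy=fz^2\}\longrightarrow B. \]
It has two disjoint sections $D_1=\{y=z=0\}$ and $D_2=\{x=z=0\}$. The coordinate $z/x$ identifies $\{x\neq0\}$ with the total space of $\alpha^{-1}$, and $D_1$ with its zero section. In the same way, $\{y\neq0\}$ is the total space of $\beta^{-1}$, with zero section $D_2$. The map $[x:z]=[fz:y]$ exhibits $W_0$ as the blow-up of the bundle of lines in $\alpha\oplus\OO_B$ along the copy of $\Delta$ in the section $x=0$. Its exceptional divisor $\{x=f=0\}$ has class $D_1-D_2+\alpha$.

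Embed $Z$ in $W_0$ by $[0:0:1]$, which is possible because $f$ vanishes on $Z$. This copy of $Z$ meets neither $D_1$ nor $D_2$.

\begin{defn}
Let $W$ be the blow-up of $W_0$ along $Z$, and let $D_3$ be the exceptional divisor.
\end{defn}

The variety $W$ is smooth, projective and rational, of dimension $11$. In particular $\pi_1(W)=1$. The divisors $D_1$, $D_2$ and $D_3$ are pairwise disjoint, and $D_3$ is a $\PP^8$-bundle over $Z$.

\begin{lemma}\label{Detect}
The classes $e_1,e_2,D_1,D_2,D_3$ form a basis of $H^2(W)$. For $j=2$ and $j=4$, the restriction map $H^j(W)\to\bigoplus_iH^j(D_i)$ is injective.
\end{lemma}

\begin{proof}
The first claim follows from the formulas for projective bundles and blow-ups. Suppose that $u+\sum y_iD_i$, with $u\in H^2(B)$, vanishes on every $D_i$. Restriction to $D_1$ and $D_2$ gives $u=y_1\alpha=y_2\beta$, so these terms are zero. Restriction to $D_3$ then gives $y_3=0$.

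Since $H^2(\Delta)=H^2(B)$, the same formulas show that every class in $H^4(W)$ has the form
\[ \gamma=u+v_1D_1+v_2D_2+\iota_*(w+c\zeta). \]
Here $u\in H^4(B)$, $v_i\in H^2(B)$, $w\in H^2(Z)$, $c$ is a scalar, $\iota$ is the inclusion of $D_3$ and $\zeta=-D_3|_{D_3}$. If $\gamma$ vanishes on $D_1$ and $D_2$, then $u=\alpha v_1=\beta v_2$. In these degrees $H^*(B)$ agrees with the polynomial ring on $e_1,e_2$, so there is a scalar $a$ with $u=a\alpha\beta$, $v_1=a\beta$ and $v_2=a\alpha$. It follows that
\[ \gamma|_{D_3}=aN\,e_2^2|_Z-w\zeta-c\zeta^2. \]
The classes $1,\zeta,\zeta^2$ are linearly independent over $H^*(Z)$, and $e_2^2|_Z\neq0$. So if $\gamma$ also vanishes on $D_3$, then $a$, $w$ and $c$ are zero.
\end{proof}

The next lemma is where we need $N\geq4$.

\begin{lemma}\label{Polarization}
There are ample rational classes $H$, $M_1$, $M_2$ on $W$ such that the quadratic form $q$ on $N^1(W)$ is negative definite on the kernel of the linear form $\lambda$, where
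\[ q(\xi)=\xi^2\cdot H\cdot M_1^4M_2^4,\qquad
\lambda(\xi)=\xi\cdot(e_1D_1+e_2D_2)\cdot M_1^4M_2^4. \]
\end{lemma}

\begin{proof}
The class $\alpha+D_1$ is nef, because it is trivial on $D_1$ and $\alpha$ is nef. The same holds for $\beta+D_2$. Let $R$ be ample on $W_0$ and set
\[ H=\alpha+\beta+D_1+D_2+\epsilon R-\delta D_3,\qquad M_i=e_i+\epsilon R-\delta D_3. \]
These classes are ample when $0<\delta\ll\epsilon$. Note that the condition in the statement is open among pairs $(q,\lambda)$ with $\lambda\neq0$.

First take $\epsilon=\delta=0$ and restrict the forms to $N^1(W_0)$. The class $e_1^4e_2^4$ is that of a product of two lines in $B$. For $\xi=x_1e_1+x_2e_2+y_1D_1+y_2D_2$, the relations $D_1D_2=0$, $D_1^2=-\alpha D_1$ and $D_2^2=-\beta D_2$ give
\begin{align*}
\lambda(\xi)&=x_1+x_2-y_1-y_2,\\
q(\xi)&=2(x_1-Ny_1)(x_2-y_1)+2(x_1-y_2)(x_2-Ny_2)\\
&\qquad+2(N+1)(x_1+x_2)(y_1+y_2)-(N+1)^2(y_1^2+y_2^2).
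\end{align*}
The kernel of $\lambda$ consists of the vectors $(x_1,x_2,y_1,y_2)=(t+u,t-u,t+v,t-v)$. On such a vector,
\[ q(\xi)=-2(N+1)(N-3)t^2-\big(2u-(N-1)v\big)^2-(N+1)^2v^2, \]
which is negative definite. Fix a rational $\epsilon>0$ so small that the condition still holds on $N^1(W_0)$ for $\delta=0$.

Now let $\delta$ vary. The form $\lambda$ does not depend on $\delta$ and $\lambda(D_3)=0$, since $D_3$ is disjoint from $D_1$ and $D_2$. For divisor classes $u_i$ from $W_0$ we have $D_3^j\cdot u_1\cdots u_{11-j}=0$ if $1\leq j\leq8$, and $D_3^9\cdot u_1u_2=u_1u_2\cdot Z$. Hence the restriction of $q$ to $N^1(W_0)$ changes by $O(\delta^9)$, the pairing of $D_3$ with $N^1(W_0)$ is $O(\delta^8)$, and
\[ q(D_3)=-\kappa\delta^7+O(\delta^8). \]
Here $\kappa>0$, being a sum of products of two ample classes on $Z$. Replace the basis vector $D_3$ by $\delta^{-7/2}D_3$. As $\delta\to0$, the matrix of $q$ then tends to the orthogonal sum of the previous form on $N^1(W_0)$ and $(-\kappa)$, while the coordinates of $\lambda$ stay fixed. The limit satisfies the condition, so any small rational $\delta>0$ will do.
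\end{proof}

We now cut $W$ down. Let $V$ be the fivefold cut out by four general members of $|m_0M_1|$ and two general members of $|m_0M_2|$, where $m_0$ is large and divisible. Put $L=m_0M_2|_V$, and let $Y\subset V$ be the threefold cut out by two general members of $|mL|$, where $m$ is large. Thus all the successive intersections are smooth and transverse to the $D_i$. For $S=V$ or $S=Y$ we write $D_i^S=D_i\cap S$. These divisors are smooth and connected.

\begin{lemma}\label{Lefschetz}
The following statements hold.
\begin{enumerate}
\item $\pi_1(Y)=1$ and $\pi_1(D_3^Y)\cong\pi_1(D_3^V)\cong\pi_1(Z)$.
\item The maps $H^4(V)\to\bigoplus_iH^4(D_i^V)$ and $H^2(Y)\to\bigoplus_iH^2(D_i^Y)$ are injective.
\item On $N^1(Y)$, the form $q(\xi)=\xi^2\cdot H$ is negative definite on the kernel of $\lambda(\xi)=\xi\cdot e_1\cdot D_1^Y+\xi\cdot e_2\cdot D_2^Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
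Part (1) is the Lefschetz theorem for $\pi_1$. The cohomological Lefschetz theorem shows that $H^4(W)\to H^4(V)$ and $H^2(W)\to H^2(Y)$ are bijective, and that $H^4(D_i)\to H^4(D_i^V)$ and $H^2(D_i)\to H^2(D_i^Y)$ are injective. So (2) follows from Lemma \ref{Detect}. As $H^2(W)$ is spanned by divisors, we also get $N^1(W)\cong N^1(Y)$. The forms in (3) are then positive multiples of those in Lemma \ref{Polarization}.
\end{proof}

\begin{prop}\label{Contraction}
Let $S=V$ or $S=Y$. There are a normal proper integral scheme $X^S$ and a morphism $\pi:S\to X^S$ with $\pi_*\OO_S=\OO_{X^S}$, which contracts the divisors $D_i^S$ to three distinct points $p_i$ and is an isomorphism over the complement of these points.
\end{prop}

\begin{proof}
For each $i$ we find an open neighbourhood $O_i$ of $D_i^S$ and a proper morphism from $O_i$ which sends $D_i^S$ to a point and is quasi-finite elsewhere. For $i=1$, restrict to $S$ the map from the total space of $\alpha^{-1}$ to the affine cone over $(B,\alpha)$. For $i=2$, use $\beta$.

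For $i=3$ we use the map $W\to B\to\PP^5$ given by the first projection, which sends $D_3$ to $b$. Its fibers on $W-D_3$ have dimension at most $6$. We count dimensions as in \cite{KV}. Since $m_0$ is large, containing a given irreducible variety of positive dimension imposes at least $6$ linear conditions on a member of $|m_0M_j|$. The fibers depend on only $5$ parameters. So each general hypersurface lowers the maximal fiber dimension by one, as long as it is positive. After six steps we find that $V-D_3^V\to\PP^5$ is quasi-finite, and we can take $O_3=S$.

Let $O_i\to O_i'$ be the Stein factorization. By Zariski's main theorem, it contracts $D_i^S$ to a point $p_i$ of the normal scheme $O_i'$ and is an isomorphism over $O_i'-\{p_i\}$. Shrink $O_i'$ so that $O_i$ misses the other two divisors, and glue the three schemes $O_i'$ to $S-\bigcup D_i^S$. The result $X^S$ receives a proper surjection from the projective variety $S$, so it is separated and proper.
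\end{proof}

Note that the inclusion $Y\subset V$ induces a morphism $X^Y\to X^V$.

\section{The second Chern character}

\begin{defn}
Let $S=V$ or $S=Y$. A vector bundle on $S$ is admissible if its restriction to each $D_i^S$ is isotrivial.
\end{defn}

For example, pullbacks from $X^S$ are admissible. Part (2) of Lemma \ref{Lefschetz} has the following immediate consequence.

\begin{lemma}\label{Easy}
An admissible bundle on $V$ has $\ch_2=0$ in $H^4(V)$. An admissible bundle on $Y$ has $c_1=0$ in $H^2(Y)$.
\end{lemma}

This argument cannot give $\ch_2=0$ on $Y$, since $H^4(Y)$ has dimension five and each $H^4(D_i^Y)$ has dimension one. We recover the missing conditions by letting $Y$ move.

For the rest of this section $k=\C$. Take $m$ so large that Theorem \ref{Nori} holds with $h=2$ for $(V,L)$ and for the three pairs $(D_i^V,L)$, and that the maps $H^0(V,L^m)\to H^0(D_i^V,L^m)$ are surjective. Let $k_0\subset\C$ be a countable algebraically closed field over which $V$, $L$ and the $D_i^V$ are defined.

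\begin{defn}
We say that $Y$ is very general if its point in $|mL|^2$ lies on no proper closed subvariety defined over $k_0$.
\end{defn}

Such points exist because $\C$ has infinite transcendence degree over $k_0$.

\begin{prop}\label{Chern}
If $Y$ is very general, every admissible bundle $E$ on $Y$ has $\ch_2(E)=0$ in $H^4(Y)$.
\end{prop}

\begin{proof}
The point defining $Y$ embeds the function field of $|mL|^2$ over $k_0$ in $\C$. The bundle $E$, the finite \'etale covers of the $D_i^Y$ and the trivializations of $E$ on them are defined over a finitely generated extension $K\subset\C$ of that function field. Choose an affine $k_0$-variety with function field $K$ which dominates $|mL|^2$. Shrink it so that the map to $|mL|^2$ is smooth and all these data spread out, and then extend scalars to $\C$.

We obtain a smooth morphism $T\to|mL|^2$, smooth families $\mathcal Y\subset V\times T$ and $\mathcal D_i\subset D_i^V\times T$ of complete intersections, a vector bundle $\mathcal E$ on $\mathcal Y$ which is isotrivial on each $\mathcal D_i$, and a point $t\in T$ with $(\mathcal Y_t,\mathcal E_t)\cong(Y,E)$. The induced map from $T$ to the parameter space of complete intersections in $D_i^V$ is smooth as well, because restriction of sections is a surjective linear map.

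The fibers of $\mathcal Y$ are threefolds, so Theorem \ref{Nori} shows that $\ch_2(\mathcal E)$ is the restriction of a class $\gamma\in H^4(V\times T)$. This class vanishes on $\mathcal D_i$, where $\mathcal E$ is isotrivial. The fibers of $\mathcal D_i$ are surfaces, so the same theorem shows that
\[ H^4(D_i^V\times T)\longrightarrow H^4(\mathcal D_i) \]
is injective. Hence $\gamma$ vanishes on $D_i^V\times T$ for all $i$. By Lemma \ref{Lefschetz}, it vanishes on $V\times\{t\}$. Restricting further to $Y$ gives $\ch_2(E)=0$.
\end{proof}

\section{The rigidity theorem}

We need an elementary inequality, in which $q(\cdot,\cdot)$ denotes the bilinear form with $q(\xi,\xi)=q(\xi)$.

\begin{lemma}\label{Lorentz}
Let $q$ be a real quadratic form of signature $(1,n)$, with $n\geq1$. Let $H$ and $A$ be vectors such that $q(H)$, $q(A)$ and $q(H,A)$ are positive. Then the quadratic form
\[ Q(\xi)=\frac{2\,q(\xi,H)\,q(\xi,A)}{q(H,A)}-q(\xi) \]
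is positive definite.
\end{lemma}

\begin{proof}
Choose a plane containing $H$ and $A$. It has signature $(1,1)$. Its orthogonal complement for $q$ is also orthogonal to it for $Q$, and $Q=-q$ is positive definite there. On the plane take coordinates in which $q=2uv$, and in which $H=(u_1,v_1)$ and $A=(u_2,v_2)$ have positive entries. Then
\[ Q(u,v)=\frac{2(v_1v_2u^2+u_1u_2v^2)}{u_1v_2+u_2v_1}. \qedhere \]
\end{proof}

\begin{prop}\label{Semistable}
Let $E$ be an admissible bundle on $Y$ with $\ch_2(E)\cdot H=0$. Then $\Phi^{e*}E$ is trivial for some $e\geq0$.
\end{prop}

\begin{proof}
The hypotheses are preserved by $\Phi^*$. So we may assume that the factors of the Harder-Narasimhan filtration $0=E_0\subset E_1\subset\dots\subset E_n=E$ are strongly semistable. Let $r_j$ be the rank of $E_j/E_{j-1}$, and put $\xi_j=c_1(E_j/E_{j-1})/r_j\in N^1(Y)$. We use the forms $q$ and $\lambda$ of Lemma \ref{Lefschetz}. The slopes $\mu_j=q(\xi_j,H)$ are strictly decreasing. By Proposition \ref{Known} and the additivity of $\ch_2$,
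\begin{equation}\label{First}
\sum_jr_j\,q(\xi_j)\geq2\ch_2(E)\cdot H=0.
\end{equation}

Each $E_j$ is saturated in $E$, so it is a subbundle outside a closed set of codimension at least two. If $r$ is its rank, the map $\det E_j\to\Lambda^rE$ is therefore nonzero on the divisor $D_i^Y$. On a finite \'etale cover of $D_i^Y$ the bundle $\Lambda^rE$ is trivial, so the dual of $\det E_j$ has a nonzero section there. Since $e_1$ and $e_2$ are nef, we get $\lambda(c_1(E_j))\leq0$. Also $c_1(E)=0$ by Lemma \ref{Easy}. Summation by parts now gives
\begin{equation}\label{Second}
\sum_jr_j\,\mu_j\,\lambda(\xi_j)=\sum_{j<n}(\mu_j-\mu_{j+1})\,\lambda(c_1(E_j))\leq0.
\end{equation}

By the Hodge index theorem, $q$ has signature $(1,4)$. Write $\lambda=q(\cdot,A)$. The orthogonal complement of $A$ is negative definite by Lemma \ref{Lefschetz}, so $q(A)>0$. We have $\lambda(H)\geq0$ by nefness, and $\lambda(H)\neq0$ because $q(H)>0$. Thus Lemma \ref{Lorentz} applies. By \eqref{First} and \eqref{Second},
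\[ \sum_jr_j\,Q(\xi_j)=\frac{2}{\lambda(H)}\sum_jr_j\,\mu_j\,\lambda(\xi_j)-\sum_jr_j\,q(\xi_j)\leq0. \]
Therefore every $\xi_j$ is zero. As the slopes are distinct, $n=1$ and $E$ is strongly semistable. Since $\pi_1(Y)=1$, part (3) of Proposition \ref{Known} finishes the proof.
\end{proof}

Putting together Lemma \ref{Easy} and Propositions \ref{Chern} and \ref{Semistable}, we arrive at the main result of this section.

\begin{thm}\label{Rigidity}
Assume one of the following:
\begin{enumerate}
\item[(a)] $k=\C$, the threefold $Y$ is very general and $S=Y$.
\item[(b)] $k=\C$ or $k=\Fp$, and $S=V$.
\end{enumerate}
If $E$ is an admissible bundle on $S$, then $\Phi^{e*}(E|_Y)$ is trivial for some $e\geq0$. In particular, $E|_Y$ is trivial if $k=\C$.
\end{thm}

\section{Applications}

So far the surface $Z$ has been arbitrary. We now use its fundamental group to produce representations that cannot be extended.

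\begin{thm}\label{Stack}
Let $G$ be a finite group. Let $k=\C$ and $d=3$, or let $k$ be any algebraically closed field and $d=5$. There is a normal proper Deligne-Mumford stack $\X$ of dimension $d$ over $k$ with a point $x$ of stabilizer $G$, such that $\X-\{x\}$ is a scheme and $G$ acts trivially on the fiber at $x$ of every vector bundle on $\X$.
\end{thm}

\begin{proof}
Choose $Z$ with a connected \'etale Galois cover of group $G$. Such a surface exists over every algebraically closed field, because $G$ acts freely on some smooth complete intersection surface (\cite{Se}, Proposition 15). We first work in case (a) or (b) of Theorem \ref{Rigidity}, and write $X=X^S$ and $X^\circ=X-\{p_3\}$.

By Lemma \ref{Lefschetz}, the cover of $Z$ pulls back to a connected $G$-cover $\tilde D\to D_3^S$, which stays connected over $D_3^Y$. For a proper scheme over a henselian local ring, finite \'etale covers are equivalent to those of the closed fiber (\cite{Ar}, Theorem 3.1). So there is an affine \'etale neighbourhood $U\to X$ of $p_3$ such that $\tilde D$ extends to a $G$-torsor $\tilde S\to S\times_XU$. After shrinking $U$, it has a single point $u$ over $p_3$ and no points over $p_1$ or $p_2$. Let $\tilde S\to\tilde U\to U$ be the Stein factorization. The scheme $\tilde U$ is normal and finite over $U$, and it is a $G$-torsor over $U-\{u\}$. Since $\tilde D$ is connected, $\tilde U$ has a single point $x$ over $u$, and $G$ fixes it.

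Put $\G_0=\tilde U\amalg X^\circ$. The equivalence relation $\G_0\times_X\G_0$ contains $\tilde U\times_U\tilde U$ as an open and closed subscheme. Define $\G_1$ by replacing this piece with $G\times\tilde U$. This changes nothing over $X^\circ$, where $\G_0\to X$ is \'etale. All the other pieces lie over $X^\circ$, because $u$ is the only point over $p_3$. So the equivalence relation over $X^\circ$ and the action of $G$ on $\tilde U$ together make $\G$ an \'etale groupoid, and $(s,t)$ is finite. Its stack $\X$ maps to $X$. This map is an isomorphism over $X^\circ$, and its pullback to $U$ is $[\tilde U/G]\to U$. Hence $\X$ is normal and proper, and the stabilizer of $x$ is $G$.

Let $E$ be a $\G$-vector bundle with fiber $\rho$ at $x$. Its restriction to $X^\circ$ pulls back to $S-D_3^S$. Its restriction to $\tilde U$ pulls back to a $G$-vector bundle on $\tilde S$, which descends to $S\times_XU$. These two bundles agree over $U-\{u\}$, so they glue, by \'etale descent, to a bundle $E_S$ on $S$. It is trivial on $D_1^S$ and $D_2^S$, and on $D_3^S$ it is $(\tilde D\times\rho)/G$. Thus $E_S$ is admissible. By Theorem \ref{Rigidity}, some $\Phi^{e*}E_S$ is trivial on $D_3^Y$. By Example \ref{Flat}, the corresponding Frobenius twist of $\rho$ is trivial, and then so is $\rho$.

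It remains to treat an arbitrary algebraically closed field $k$ when $d=5$. Let $k_0$ be the algebraic closure of the prime field in $k$. The construction of $V$ and $\X$ involves only general choices, so it can be done over $k_0$. The theorem holds over $k_0$, directly if $k_0=\Fp$ and by extension of scalars to $\C$ if $k_0=\overline{\Q}$. A bundle on $\X_k$ spreads out over a $k_0$-variety. Nontriviality of the action of $G$ is an open condition on that variety, so it would hold at some $k_0$-point, which is impossible.
\end{proof}

Lemma \ref{Faithful} now gives the answer to Question 2.1 of \cite{AHL}.

\begin{cor}\label{Quotient}
If $G\neq1$, the stack $\X$ is not a global quotient, and it admits no finite flat surjection from an algebraic space.
\end{cor}

Over $\C$ the theorem also holds for holomorphic bundles on $\X$. Indeed, the same gluing produces a holomorphic bundle on the projective variety $S$, and this bundle is algebraic by GAGA. So for $G\neq1$, none of the faithful topological bundles on $\X$ provided by \cite{P} has a holomorphic structure.

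Finally we turn to Brauer groups. The classes that we use are supported at a singular point, like those considered by Grothendieck in \cite{Gr}, II, Remark 1.11(b).

\begin{thm}\label{Brauer}
Let $Z=C\times\PP^1$, where $C$ is an elliptic curve.
\begin{enumerate}
\item If $k=\C$ and $Y$ is very general, then $\Br(X^Y)=0$, and $\Br'(X^Y)$ contains $(\Q/\Z)^2$.
\item Let $k$ be any algebraically closed field, and construct $X^V$ over the algebraic closure of its prime field. For every $n$ invertible in $k$, the group $\Br'(X^V_k)$ contains a copy of $(\Z/n)^2$ which meets $\Br(X^V_k)$ only in zero.
\end{enumerate}
\end{thm}

\begin{proof}
We begin again in case (a) or (b) of Theorem \ref{Rigidity}. Let $n$ be prime to $p$. By proper base change, $\pi_*\mu_n=\mu_n$, and $R^1\pi_*\mu_n$ is supported at the points $p_i$, with stalks $H^1(D_i^S,\mu_n)$. The Leray spectral sequence gives an exact sequence
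\[ H^1(S,\mu_n)\longrightarrow\bigoplus_iH^1(D_i^S,\mu_n)\longrightarrow H^2(X^S,\mu_n). \]
By Lemma \ref{Lefschetz}, $H^1(D_3^S,\mu_n)=H^1(Z,\mu_n)\cong(\Z/n)^2$. So we obtain a homomorphism
\[ \theta^S:H^1(Z,\mu_n)\longrightarrow H^2(X^S,\mu_n)\longrightarrow\Br'(X^S). \]
It is natural for the inclusions $\mu_n\subset\mu_{nn'}$, and $\theta^V$ pulls back to $\theta^Y$ along $X^Y\to X^V$.

We claim that $\theta^Y$ is injective. The first of its two maps is injective because $\pi_1(Y)=1$. By the Kummer sequence, the kernel of the second is $\Pic(X^Y)/n$. The pullback to $Y$ of a line bundle $\Lambda$ on $X^Y$ has $c_1=0$, by Lemma \ref{Easy}. So $\pi^*\Lambda^{p^e}$ is trivial for some $e$, by Proposition \ref{Semistable}, and $\Lambda^{p^e}$ is trivial by the projection formula. Hence $\Pic(X^Y)/n=0$, which proves the claim.

Now let $\A$ be an Azumaya algebra on $X^S$, and let $\A'$ be its pullback to $X^Y$. The bundle $\pi^*\A$ is admissible. By Theorem \ref{Rigidity} and the projection formula, some $\Phi^{e*}\A'$ is trivial as a vector bundle. Since $H^0(X^Y,\OO)=k$, the evaluation map
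\[ H^0(X^Y,\Phi^{e*}\A')\otimes_k\OO_{X^Y}\longrightarrow\Phi^{e*}\A' \]
is an isomorphism of algebras. Looking at one fiber, we see that $\Phi^{e*}\A'$ is a matrix algebra over $\OO_{X^Y}$. The map $\Phi^*$ is multiplication by $p$ on $H^2(X^Y,{\mathbb G}_m)$, so $p^e[\A']=0$.

In case (a) we have $p=1$ and $\A'=\A$, so $\Br(X^Y)=0$. Passing to the limit over $n$, the maps $\theta^Y$ embed the torsion subgroup $(\Q/\Z)^2$ of $\Pic(Z)$ in $\Br'(X^Y)$. This proves (1).

In case (b), suppose that $\theta^V(c)=[\A]$. Then $\theta^Y(c)$ is killed both by $n$ and by $p^e$, so $c=0$. This proves (2) over $\C$ and $\Fp$, and hence over $\overline{\Q}$. Let $k$ be arbitrary, with $k_0$ as before. An Azumaya algebra on $X^V_k$ with class $\theta^V(c)$ spreads out over a $k_0$-variety, and so does the equality of classes, since \'etale cohomology commutes with the limits involved. Specializing at a $k_0$-point gives $c=0$ once more.
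\end{proof}

The fivefold $X^V$ and any one of the classes $\theta^V(c)$ can be defined over a finite extension of the prime field. So Grothendieck's question also has a negative answer for normal proper varieties over number fields, and over finite fields of every characteristic.

\begin{thebibliography}{EHKV}

\bibitem[AHL]{AHL} J. Alper and D. Halpern-Leistner, \emph{The intrinsic approach to moduli theory}, arXiv:2603.21412.

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969), 23--58.

\bibitem[C]{C} J. Cantarero, \emph{Equivariant $K$-theory, groupoids and proper actions}, J. K-Theory 9 (2012), 475--501.

\bibitem[dJ]{dJ} A. J. de Jong, \emph{A result of Gabber}, preprint.

\bibitem[EHKV]{EHKV} D. Edidin, B. Hassett, A. Kresch and A. Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. 123 (2001), 761--777.

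\bibitem[Ga]{Ga} O. Gabber, \emph{Some theorems on Azumaya algebras}, Lecture Notes in Math. 844, Springer, 1981, 129--209.

\bibitem[Gr]{Gr} A. Grothendieck, \emph{Le groupe de Brauer I, II}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.

\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[J]{J} U. Jannsen, \emph{Mixed motives and algebraic $K$-theory}, with appendices by S. Bloch and C. Schoen, Lecture Notes in Math. 1400, Springer, 1990.

\bibitem[KV]{KV} A. Kresch and A. Vistoli, \emph{On coverings of Deligne-Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004), 188--192.

\bibitem[LS]{LS} H. Lange and U. Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. 156 (1977), 73--83.

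\bibitem[La]{La} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004), 251--276.

\bibitem[LO]{LO} W. L\"uck and B. Oliver, \emph{The completion theorem in $K$-theory for proper actions of a discrete group}, Topology 40 (2001), 585--616.

\bibitem[M]{M} S. Mathur, \emph{The resolution property via Azumaya algebras}, J. Reine Angew. Math. 774 (2021), 93--126.

\bibitem[N]{N} M. V. Nori, \emph{Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. 111 (1993), 349--373.

\bibitem[P]{P} J. Pardon, \emph{Enough vector bundles on orbispaces}, Compos. Math. 158 (2022), 2046--2081.

\bibitem[S1]{S1} S. Schr\"oer, \emph{On non-projective normal surfaces}, Manuscripta Math. 100 (1999), 317--321.

\bibitem[S2]{S2} S. Schr\"oer, \emph{There are enough Azumaya algebras on surfaces}, Math. Ann. 321 (2001), 439--454.

\bibitem[Se]{Se} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 24--53.

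\bibitem[Si]{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992), 5--95.

\bibitem[T]{T} B. Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. 577 (2004), 1--22.

\bibitem[UY]{UY} K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986), S257--S293.

\bibitem[V1]{V1} C. Voisin, \emph{A counterexample to the Hodge conjecture extended to K\"ahler varieties}, Int. Math. Res. Not. 2002, no. 20, 1057--1075.

\bibitem[V2]{V2} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
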